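\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem{lema}{Lemma}
\newtheorem{prop}[lema]{Proposition}

\newcommand{\conn}{\operatorname{conn}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\HH}{\widetilde{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Random graphs and the Aharoni-Berger-Ziv bound]{Random graphs and the Aharoni-Berger-Ziv bound for the connectivity of independence complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Aharoni-Berger-Ziv lower bound $\psi(G)$ for the connectivity of the independence complex $I_G$ is known not to be always exact. We prove that it is almost never exact: for almost every graph on $n$ vertices, $\psi(G)\sim\frac12\log_2 n$, whereas the connectivity of $I_G$ is asymptotic to $\log_2 n$. The main step is a vanishing result for the integral homology of random clique complexes, which also proves a conjecture of Kahle.
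\end{abstract}

\subjclass[2020]{05C69, 05C80, 05E45, 55U10.}

\keywords{Independence complexes, topological connectivity, random graphs, clique complexes, integral homology.}

\maketitle

An edge $e$ of a finite simple graph $G$ determines two smaller graphs. In $G-e$ only the edge is deleted, and in $G\smallsetminus e$ both ends of $e$ are deleted together with all their neighbors. The number $\psi(G)$ is $-2$ if $G$ has no vertices, $+\infty$ if $G$ has vertices but no edges, and otherwise
$$\psi(G)=\max_{e}\ \min\{\psi(G-e),\ \psi(G\smallsetminus e)+1\}.$$

The independent sets of $G$ form the \textit{independence complex} $I_G$. We write $\conn(I_G)$ for the supremum of the integers $k$ such that $I_G$ is $k$-connected. Building on work of Meshulam \cite{Mes}, Aharoni, Berger and Ziv obtained the inequality
\begin{equation}\label{abz}
\psi(G)\le \conn(I_G)
\end{equation}
and conjectured that it is always an equality \cite[Theorem 2.3, Conjecture 2.4]{Aha}. Kawamura \cite{Kaw} confirmed this for chordal graphs. Barmak \cite{Bar} deduced from the undecidability of simple connectivity that a counterexample must exist. Adamaszek and Barmak \cite{AB} then showed that equality holds when $I_G$ is not simply connected, and constructed graphs with $\psi(G)=l$ and $\conn(I_G)=k$ for all $1\le l<k\le\infty$ (their $\psi$ is ours plus $2$). These results leave open whether counterexamples are exceptional. We will show that almost every graph is one, and we will find the asymptotic value of both sides of \eqref{abz}.

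Let $0<p<1$ and $b=1/p$. Denote by $G_n$ the random graph on $[n]=\{1,\dots,n\}$ in which each pair is, independently, a \textit{non-edge} with probability $p$. Then $X_n=I_{G_n}$ is the random clique complex usually called $X(n,p)$. A property holds \textit{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$.

\begin{teoA}
For every fixed $0<p<1$ there is a constant $C$ such that w.h.p.
$$\left|\psi(G_n)-\tfrac12\log_b n\right|\le C\log\log n$$
and
$$\log_b n-C(\log\log n)^2\le \conn(I_{G_n})\le\log_b n .$$
In particular, taking $p=1/2$, the Aharoni-Berger-Ziv Conjecture fails for a proportion $1-o(1)$ of the graphs on $[n]$, and it fails by a factor $2+o(1)$.
\end{teoA}

The difficulty lies in the lower bound for the connectivity. The best earlier bound that we know of comes from domination arguments (\cite{Mes}, \cite[Theorem 3.1]{Kah1}) and is $(\frac12-o(1))\log_b n$, which does not separate $\conn(I_{G_n})$ from $\psi(G_n)$. The same factor $2$ appears when the degree $k$ is fixed and $p$ depends on $n$. Kahle proved that w.h.p. $\HH_k(X_n;\mathbb{Z})=0$ if $np^{2k+1}\ge(2k+1+\epsilon)\log n$, and conjectured that $p=n^{-\alpha}$ with $\alpha<1/(k+1)$ is enough \cite[Section 3]{Kah1}. He later showed that the sharp threshold for rational coefficients is $np^{k+1}=(\frac k2+1)\log n$ \cite[Theorem 1.1]{Kah2}. The case of $k=1$ and coefficients $\mathbb{Z}/2$ is due to DeMarco, Hamm and Kahn \cite{DHK}. Our method gives the integral statement.

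\begin{teoB}
\textup{(i)} For every $d\ge0$ there is a constant $C_d$ such that, if $np^{d+1}\ge C_d\log n$, then w.h.p. $\HH_k(X_n;\mathbb{Z})=0$ for all $k\le d$.

\textup{(ii)} If $d\ge3$ and $\frac1{d+1}<\alpha<\frac1d$ are fixed and $p=n^{-\alpha}$, then w.h.p. $X_n$ is homotopy equivalent to a wedge of $d$-dimensional spheres.
\end{teoB}

In view of the rational threshold, part (i) is optimal up to the value of $C_d$. Part (ii) is Kahle's bouquet-of-spheres conjecture (see \cite{Kah3}) for $p$ a power of $n$.

We will add vertices one at a time and show that each new vertex kills, on average, a definite proportion of the homology. Reducing homology by successive random additions, and controlling torsion with Hadamard's inequality, are ideas used by Hoffman, Kahle and Paquette \cite{HKP} for complexes whose top faces are independent. Here that independence is replaced by the following lemma. Once a large part $A$ of the link of the new vertex has been revealed, it provides generating cycles with few vertices outside $A$.

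From now on homology is reduced and has integer coefficients. The empty set is a simplex of dimension $-1$, so $\HH_{-1}(K)=0$ if and only if $K$ has a vertex, and $\HH_i(K)=0$ for $i<-1$. Induced subcomplexes and subgraphs are written $K[W]$ and $G[W]$. Logarithms without a base are natural. The inequalities of Chernoff, Azuma and Tur\'an can be found in \cite{AS}.

\begin{lema}\label{gen}
Let $A$ be a set of vertices of a finite simplicial complex $K$ and let $k,j\ge0$. For each simplex $\tau$ disjoint from $A$, possibly empty, let $K_\tau=\{\sigma\subseteq A \mid \sigma\cup\tau\in K\}$, and assume that
\begin{enumerate}
\item[(a)] $\HH_{k-1-|\tau|}(K_\tau)=0$;
\item[(b)] $\HH_{k-|\tau|}(K_\tau)=0$ if $|\tau|>j$.
\end{enumerate}
Then $\HH_k(K)$ is the sum of the images of the groups $\HH_k(K[A\cup\tau])$, over those $\tau$ with $|\tau|\le j$.
\end{lema}

\begin{proof}
Orient the simplices $\tau$ disjoint from $A$. An $i$-chain $c$ of $K$ is uniquely a sum of \textit{terms} $\tau*c_\tau$, where $c_\tau$ is an $(i-|\tau|)$-chain of $K_\tau$, and
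$$\partial(\tau*c_\tau)=(\partial\tau)*c_\tau+(-1)^{|\tau|}\tau*\partial c_\tau .$$
Suppose that $c$ is a cycle and that $\tau$ has maximum cardinality subject to $c_\tau\ne0$. Then $c_\tau$ is a cycle. If $c_\tau=\partial y$ in $K_\tau$, subtracting $(-1)^{|\tau|}\partial(\tau*y)$ from $c$ removes the term of index $\tau$, and the only other terms it changes are indexed by proper faces of $\tau$. By (a), this reduction is always possible when $i=k-1$. Iterating it, we see that a $(k-1)$-cycle whose terms are all indexed by proper faces of a given simplex is the boundary of a chain with the same property.

Now let $z\neq 0$ be a $k$-cycle and take $\tau$ of maximum cardinality with $z_\tau\neq0$. If $|\tau|>j$, condition (b) allows us to apply the reduction. If $|\tau|\le j$, the previous paragraph shows that the $(k-1)$-cycle $\partial(\tau*z_\tau)=(\partial\tau)*z_\tau$ equals $\partial w$, for a chain $w$ whose terms are indexed by proper faces of $\tau$ (with $w=0$ if $\tau=\emptyset$). Then $\tau*z_\tau-w$ is a cycle of $K[A\cup\tau]$, and we subtract it from $z$. In both cases the term of index $\tau$ disappears and any other term that changes has an index of smaller cardinality. After finitely many steps we reach $0$.
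\end{proof}

\begin{lema}\label{grp}
Let $\Gamma=\Gamma_1+\dots+\Gamma_N$ be a finitely generated abelian group. Let $J$ be a random subset of $[N]$ with $\PP(i\in J)\ge\delta$ for each $i$, and let $\Gamma'=\Gamma/\sum_{i\in J}\Gamma_i$. Then $\EE\rk\Gamma'\le(1-\delta)\rk\Gamma$. If $\Gamma$ is finite, then $\EE\log_2|\Gamma'|\le(1-\delta)\log_2|\Gamma|$.
\end{lema}

\begin{proof}
Let $\ell$ be the rank or, in the finite case, the logarithm of the order. It is non-negative and additive on short exact sequences. Put $S_i=\sum_{h\le i}\Gamma_h$ and $R_i=\sum_{h\le i,\,h\in J}\Gamma_h$. For $i\in J$ the natural map $R_i/R_{i-1}\to S_i/S_{i-1}$ is onto. Hence $\ell(R_N)\ge\sum_{i\in J}\ell(S_i/S_{i-1})$, and the expectation of this sum is at least $\delta\ell(\Gamma)$.
\end{proof}

If $K$ has at most $n$ vertices, then
\begin{equation}\label{size}
\rk\HH_k(K)\le n^{k+1},\quad\text{and}\quad \log_2|\HH_k(K)|\le n^{k+1}\ \text{ if $\HH_k(K)$ is finite.}
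\end{equation}
Indeed, a finite $\HH_k(K)$ embeds in the torsion subgroup of the cokernel of $\partial_{k+1}$. The order of this subgroup divides every minor of $\partial_{k+1}$ of size $\rho=\rk\partial_{k+1}\le\binom n{k+1}$, so it is at most $(k+2)^{\rho/2}$ by Hadamard's inequality.

The next statement has enough free parameters to cover both theorems.

\begin{prop}\label{van}
Let $0<p<1$, let $n\ge1$ and $d\ge0$ be integers, and let $L\ge d+1$, $M>0$ and $\frac12\ge\epsilon_0\ge\dots\ge\epsilon_d>0$ be real numbers. Put $m_{-1}=M$ and, for $0\le k\le d$,
$$m_k=b\,e^{3\epsilon_k}m_{k-1},\qquad j_k=\min\left\{k+1,\ \left\lceil \frac{\log b}{\epsilon_k}\right\rceil\right\}.$$
Suppose that
\begin{equation}\label{hyp}
\epsilon_k^2M\ge32L\quad\text{and}\quad \epsilon_km_k\,(p\epsilon_k/2)^{j_k}\ge4L\qquad(0\le k\le d).
\end{equation}
Then for $-1\le k\le d$ and every integer $m$ with $m_k\le m\le n$,
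$$\PP\big(\HH_k(X_m)\ne0\big)\le\theta_k:=n^{3(k+1)}e^{-L}.$$
\end{prop}

\begin{proof}
We use induction on $k$. The case $k=-1$ holds because $m>0$. Let $k\ge0$, $\epsilon=\epsilon_k$, $j=j_k$ and $h=\lceil\epsilon m/4\rceil$. By \eqref{hyp} we have $n\ge m\ge M\ge128$ and $\epsilon m\ge8$, so
$$m-2h\ge(1-3\epsilon/4)m\ge e^{-\epsilon}m_k\ge M .$$
Put $a=pe^{-\epsilon}$ and $q=(p-a)/(1-a)$, and note that $q\ge p\epsilon/2$. We build $G_m$ from $G_{m-2h}$ in steps $s=m-2h,\dots,m-1$. At step $s$ we choose sets $A_s,B_s\subseteq[s]$, putting each element in $A_s$ with probability $a$ and in $B_s$ with probability $q$, independently of all other choices. The non-neighbors of $s+1$ in $[s]$ are declared to be the elements of $A_s\cup B_s$. This gives the correct distribution, since $a+(1-a)q=p$. Call step $s$ \textit{good} if the pair $(X_s,A_s)$ satisfies (a) and (b) of Lemma \ref{gen}, and
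\begin{enumerate}
\item[(c)] $\HH_{k-1}(X_s[A_s\cup B_s])=0$.
\end{enumerate}

We first bound the probability that a step is not good. Fix $\tau\subseteq[s]$ of cardinality $t$. Condition (a) is automatic for $\tau$ unless $t\le k$, and (b) is automatic unless $j<t\le k+1$. Let $W$ be the set of vertices of $A_s\setminus\tau$ with no neighbor in $\tau$. If $\tau$ is a simplex disjoint from $A_s$, then $(X_s)_\tau=X_s[W]$. The set $W$ is independent of $G_s[[s]\setminus\tau]$, so, given $W$, the complex $X_s[W]$ is distributed as $X_{|W|}$. For $t\le k+1$ we have $t\le L\le\epsilon s/4$, hence $s-t\ge e^{-\epsilon/2}s$, and $|W|$ is binomial with mean
$$\mu=(s-t)ap^t\ge e^{-5\epsilon/2}m_kp^{t+1}=e^{\epsilon/2}y,\qquad\text{where } y=m_{k-1}p^t.$$
If $t\le k$, then $y\ge m_{k-1-t}$. If $j<t\le k+1$, then $j=\lceil(\log b)/\epsilon\rceil$, and since the $\epsilon_i$ are non-increasing,
$$y\ge p\,e^{3(t-1)\epsilon}m_{k-t}\ge p\,e^{3j\epsilon}m_{k-t}\ge m_{k-t}.$$
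In both cases $y\ge M$, and Chernoff's inequality gives
$$\PP(|W|<y)\le\PP\big(|W|<(1-\epsilon/4)\mu\big)\le e^{-\epsilon^2\mu/32}\le e^{-L}.$$
By induction, (a) fails for $\tau$ with probability at most $e^{-L}+\theta_{k-1-t}\le2\theta_{k-1-t}$, and (b) fails with probability at most $2\theta_{k-t}$. The set $A_s\cup B_s$ is independent of $G_s$ and contains $A_s$, so the estimate for $t=0$ also shows that (c) fails with probability at most $2\theta_{k-1}$. There are at most $n$ steps. Thus the probability that some step is not good is at most
\begin{equation}\label{bad}
n\Big(2\theta_{k-1}+2\sum_{t=0}^{k}n^t\theta_{k-1-t}+2\sum_{t=1}^{k+1}n^t\theta_{k-t}\Big)\le\frac{3\theta_k}{n}.
\end{equation}

We now follow the groups $\Gamma^s=\HH_k(X_s)$. The complex $X_{s+1}$ is obtained from $X_s$ by attaching a cone over $X_s[A_s\cup B_s]$, so there is an exact sequence
$$\HH_k(X_s[A_s\cup B_s])\to\Gamma^s\to\Gamma^{s+1}\to\HH_{k-1}(X_s[A_s\cup B_s]).$$
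Condition on $A_s$ and on all choices made before step $s$, and suppose that (a) and (b) hold. By Lemma \ref{gen}, $\Gamma^s$ is the sum of the images $\Gamma_\tau$ of the groups $\HH_k(X_s[A_s\cup\tau])$ with $|\tau|\le j$. The set $B_s$ is independent of the data on which we conditioned, so it contains each of these $\tau$ with probability at least $\delta=q^j$. Whenever (c) holds, $\Gamma^{s+1}$ is a quotient of $\Gamma^s/\sum_{\tau\subseteq B_s}\Gamma_\tau$. Let $\chi_s$ be the indicator of the event that all steps before $s$ are good. Lemma \ref{grp} yields
$$\EE(\chi_{s+1}\rk\Gamma^{s+1})\le(1-\delta)\,\EE(\chi_s\rk\Gamma^s).$$
By \eqref{hyp}, $\delta h\ge L$. It follows from \eqref{size} and Markov's inequality that
$$\PP(\chi_{m-h}=1,\ \Gamma^{m-h}\text{ is infinite})\le n^{k+1}e^{-L}.$$
If $\Gamma^{m-h}$ is finite, the later groups remain finite as long as the steps are good. On this event we repeat the argument for the last $h$ steps, with $\log_2|\Gamma^s|$ in place of the rank, and obtain
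$$\PP(\chi_m=1,\ \Gamma^{m-h}\text{ is finite},\ \Gamma^m\ne0)\le n^{k+1}e^{-L}.$$
Together with \eqref{bad}, this gives $\PP(\Gamma^m\ne0)\le3\theta_k/n+2n^{k+1}e^{-L}\le\theta_k$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For (i), take $\epsilon_k=\frac12$, $L=(3d+4)\log n$ and $M=4^{d+4}L$. Since $j_k\le k+1$ and $m_k\ge b^{k+1}M$, the inequalities \eqref{hyp} hold. With $C_d=(3d+4)4^{d+4}e^{3(d+1)/2}$, the hypothesis says that $m_d\le n$. By Proposition \ref{van}, the conclusion fails with probability at most $(d+1)/n$.

In (ii), $X_n$ is w.h.p. simply connected because $\alpha<1/3$ \cite[Theorem 3.4]{Kah1}. By (i) and the Hurewicz Theorem it is w.h.p. $(d-1)$-connected. Malen \cite{Mal} proved that for $\frac1{d+1}<\alpha<\frac1d$ it collapses w.h.p. to a complex of dimension at most $d$. A $(d-1)$-connected complex of dimension at most $d$ is homotopy equivalent to a wedge of $d$-spheres.
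\end{proof}

To estimate $\psi$ we need an upper bound for the connectivity which holds in many induced subgraphs at once, so its failure probability has to be very small. As in \cite[Theorem 3.5]{Kah1}, we look for an octahedral sphere containing a maximal simplex. The probabilistic argument adapts devices of Bollob\'as \cite{Bol} and Frieze \cite{Fri}.

\begin{lema}\label{up}
Fix $0<p<1$. For all sufficiently large $s$,
$$\PP\big(\conn(X_s)>\log_b s\big)\le\exp(-s^{1/10}).$$
\end{lema}

\begin{proof}
Let $r$ be the largest integer such that $x=sp^r$ is at least $(\log s)^{3/4}$. Then $x<b(\log s)^{3/4}$, $r\le\log_b s$ and $r\sim\log_bs$. A \textit{frame} in a graph is a sequence $(u_1,v_1,\dots,u_r,v_r)$ of distinct vertices among which the edges are exactly $u_1v_1,\dots,u_rv_r$. It is \textit{essential} if $\{u_1,\dots,u_r\}$ is a maximal independent set of the graph. A frame spans an $(r-1)$-sphere in the independence complex. If the frame is essential, the fundamental cycle of this sphere involves a maximal simplex, and so it is not a boundary. It is therefore enough to find an essential frame in $G_s$.

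Let $Z$ be the number of essential frames and $Y$ the maximum number of pairwise vertex-disjoint essential frames. Let $\Delta$ be the number of ordered pairs of frames, possibly equal, with a common vertex. Tur\'an's Theorem, applied to the intersection graph of the essential frames, gives $Z^2\le Y\Delta$. By the Cauchy-Schwarz inequality, $(\EE Z)^2\le\EE Y\,\EE\Delta$. A sequence of $2r$ distinct vertices is a frame with probability $\rho=(1-p)^rp^{\binom{2r}2-r}$. With $\nu=s^{2r}\rho$, and using $x=o(\log s)$, we get
$$\EE Z=(1-o(1))\,\nu\,(1-p^r)^{s-2r}=\nu s^{-o(1)}.$$

Consider two frames with exactly $i$ common vertices. These can be chosen in the first frame in $\binom{2r}i$ ways. They can be placed in the second in at most $(2r)^{\min\{i,r\}}$ ways, because the position of one end of a common edge determines that of the other. The prescribed graph on the common vertices has probability at least $p^{i^2/2}c^{-i}$, where $c=1/(1-p)$. Therefore
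$$\EE\Delta\le\nu^2\sum_{i=1}^{2r}T_i,\qquad T_i=\binom{2r}i(2r)^{\min\{i,r\}}\left(\frac{c\,p^{-i/2}}{s}\right)^i .$$
We have $T_1=O(r^2/s)$. For $2\le i\le r$ we have $p^{-i/2}\le\sqrt s$, so $T_i\le(4cr^2/\sqrt s)^i$. For $i=2r-h>r$ we have $p^{-i/2}/s=p^{h/2}/x$, so
$$T_i\le(8c^2r/x^2)^r\,(xp^{r/2})^h\le s^{-2}$$
for large $s$, since $r/x^2\to0$ and $xp^{r/2}\to0$. Hence $\EE\Delta=O(\nu^2r^4/s)$ and $\EE Y\ge s^{1-o(1)}$. As $Y\le s$, it follows that $\PP(Y\ge2s^{0.9})\ge1/s$.

Let $D$ be the least cardinality of a set $R\subseteq[s]$ such that $G_s$ can be turned into a graph with $Y\ge2s^{0.9}$ by changing only pairs which meet $R$. Changing the pairs at one vertex alters $D$ by at most $1$. By Azuma's inequality for vertex exposure, each of the events $D\ge\EE D+u$ and $D\le\EE D-u$ has probability at most $e^{-u^2/(2s)}$, for $u\ge0$. Since $\PP(D=0)\ge1/s$, we get $\EE D\le\sqrt{2s\log s}$, and then $\PP(D>s^{0.6})\le\exp(-s^{0.2}/3)$.

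If $D\le s^{0.6}$, there is a set $R$ with $|R|\le s^{0.6}$ such that the graph $G_s[[s]\setminus R]$ has at least $s^{0.9}$ disjoint essential frames. Fix $R$, condition on a graph $G_s[[s]\setminus R]$ with this property, and choose such a family of frames. Each member fails to be essential in $G_s$ with probability at most $|R|p^r\le\frac12$. These events depend on disjoint sets of pairs, so they are independent. Summing over $R$, the probability that $G_s$ has no essential frame is at most
\[\exp(-s^{0.2}/3)+(s+1)^{s^{0.6}}2^{-s^{0.9}}\le\exp(-s^{1/10}).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem A]
Write $G=G_n$ and $\lambda=\log n$, and assume that $n$ is large. Implied constants may depend on $p$. For $T\subseteq[n]$, let $U(T)$ be the set of vertices outside $T$ with no neighbor in $T$. Let $t$ be the largest integer with $np^{2t}\ge\lambda^{30}$, so that $t=\frac12\log_bn-O(\log\lambda)$.

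If $|T|=2t$, Chernoff's inequality shows that $\lambda^{30}/2\le|U(T)|\le2b^2\lambda^{30}$ except with probability $\exp(-\Omega(\lambda^{30}))$. Given $U(T)$, the graph $G[U(T)]$ is distributed as $G_{|U(T)|}$. By Lemma \ref{up} and \eqref{abz}, the property
\begin{equation}\label{all}
U(T)\ne\emptyset\quad\text{and}\quad\psi(G[U(T)])\le w:=\log_b(2b^2\lambda^{30})
\end{equation}
fails with probability $\exp(-\Omega(\lambda^3))$. There are at most $n^{2t}=\exp(O(\lambda^2))$ sets $T$ of cardinality $2t$, so w.h.p. \eqref{all} holds for all of them. Assume that this is the case.

We claim that $\psi(G[U(T)])\le w+t-i$ whenever $|T|=2i\le2t$. For $i=t$ this is \eqref{all}. For $i<t$, take $T'\supseteq T$ of cardinality $2t$. The graph $G[U(T')]$ is non-empty and has finite $\psi$, so it has an edge. Hence $G[U(T)]$ has an edge too. For every edge $e$ of $G[U(T)]$ we have $G[U(T)]\smallsetminus e=G[U(T\cup e)]$, and the definition of $\psi$ gives
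$$\psi(G[U(T)])\le1+\max_e\psi(G[U(T\cup e)]).$$
The claim follows by descending induction on $i$. Taking $T=\emptyset$ we obtain $\psi(G)\le t+w$.

The lower bound for $\psi$ is the total domination argument of \cite{Mes}. For $i\ge0$, say that a graph $H$ has property $P_i$ if for each set of at most $2i$ vertices there is a vertex adjacent to none of them. We show that $P_i$ implies $\psi(H)\ge i-1$, by induction on the number of edges. Such an $H$ is non-empty, so we may assume that it has an edge $e$. Then $H-e$ has $P_i$. If $i\ge1$, then $H\smallsetminus e$ has $P_{i-1}$, as one sees by adding the ends of $e$ to the given set. If $i=0$, we use that $\psi\ge-2$ for all graphs. In either case $\psi(H-e)\ge i-1$ and $\psi(H\smallsetminus e)\ge i-2$, as required. By \eqref{all}, $G$ has $P_t$. Thus $t-1\le\psi(G)\le t+w$, which proves the first assertion.

The inequality $\conn(X_n)\le\log_bn$ holds w.h.p. by Lemma \ref{up}. For the remaining inequality we apply Proposition \ref{van} with
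$$L=\lambda^3,\qquad M=\lambda^6,\qquad\epsilon_k=\min\left\{\frac12,\ \frac{2\log(k+3)}{k+3}\right\}$$
and an integer $d\le\log_bn$ to be chosen. The sequence $\epsilon_k$ is non-increasing, and $\epsilon_k\ge1/\lambda$ for $k\le\log_bn$. This gives the first inequality in \eqref{hyp}. As $k\to\infty$,
$$j_k\log(2b/\epsilon_k)=\left(\tfrac12+o(1)\right)k\log b .$$
Hence there is a constant $c_0=c_0(p)>0$ such that $(p\epsilon_k/2)^{j_k}\ge c_0p^{k+1}$ for all $k\ge0$. The left side of the second inequality in \eqref{hyp} is then at least $c_0\lambda^5\ge4L$. Finally,
$$m_d=\lambda^6b^{d+1}\exp\Big(3\sum_{k=0}^d\epsilon_k\Big)\le b^{d}\exp\big(O((\log\lambda)^2)\big).$$
So $m_d\le n$ for $d=\lceil\log_bn-C(\log\lambda)^2\rceil$, if the constant $C$ is large enough. By Proposition \ref{van}, $\HH_k(X_n)=0$ for all $k\le d$, except with probability at most $(d+1)n^{3(d+1)}e^{-\lambda^3}=o(1)$. Moreover $X_n$ is w.h.p. simply connected by \eqref{abz}, since $\psi(G)\ge t-1\ge1$. By the Hurewicz Theorem, $X_n$ is w.h.p. $d$-connected.
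\end{proof}

\end{document}
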